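\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Donsker--Varadhan asymptotics for random walks driven by arbitrary symmetric measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an infinite countable amenable group and let $\mu$ be any symmetric
probability measure whose support generates $G$. Let $R_n$ be the range of the
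associated random walk and $\Lambda$ its spectral profile. We prove that
$-\log \E(e^{-\kappa|R_n|})\sim J(n)=\min_v\{\kappa v+n\Lambda(v)\}$, with no
moment, regularity or scaling assumption. For transient walks the relative error
is $O(\sqrt{J(n)/n})$. This is optimal and gives a remainder of surface order on
$\mathbb Z^d$, $d\ge3$. We also obtain the exact logarithmic asymptotics of the
return probability of switch-walk-switch walks on amenable wreath products.
\end{abstract}

\noindent{\bf MSC:} 20F65, 60B15, 60F10, 60J10 \vspace{.1in}

\noindent{\bf Key words:} Random walk, range, spectral profile, large deviations,
wreath product

\section{Introduction}

This article concerns the probability that a random walk on a group visits few
sites, and the return probabilities on wreath products, which are governed by the
same event. The driving measure is symmetric and otherwise arbitrary. It may be
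spread-out, with tails as heavy and as irregular as one likes.

Throughout, $G$ is an infinite countable group, $\mu$ is a symmetric probability
measure whose support generates $G$, and $(X_k)$ is the walk driven by $\mu$ with
$X_0=e$. Its range and local times are
$$R_n=\{X_0,\dots,X_{n-1}\},\qquad l_n(x)=\#\{0\le k<n: X_k=x\}.$$

Saloff-Coste and Zheng \cite{SCZ} asked when upper and lower bounds for spread-out
walks can be made to match. They established a property called strong control for
several families of measures on groups of polynomial growth; see
\cite{CKSWZ1,CKSWZ2,SZh} for later work on such measures. As an application they
bounded from below the return probability on a wreath product, by forcing the walk
on the base group to stay in a ball.

We ask whether confinement to a well-chosen set accounts for the whole exponent,
including the constant. For walks on $\mathbb Z^d$ attracted to a stable law, it
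does, by the theorem of Donsker and Varadhan \cite{DV}. Their proof rescales the
walk and reduces the problem to a bounded region. So does Sznitman's method of
enlargement of obstacles \cite{Sz,An}. A general measure has no scaling limit, and
the known general results \cite{Er,SCZ-iso} lose a constant factor in the
exponent. We show that the answer is positive for every amenable $G$ and every
$\mu$. The proof is quantitative, and it improves the known error term even for
simple random walk on $\mathbb Z^d$.

\subsection{Main definitions}

Set $Pf(x)=\sum_yf(xy)\mu(y)$ and $L=I-P$. Norms and inner products are those of
$\ell^2(G)$, and
$$\En(f)=\langle f,Lf\rangle=\frac12\sum_{x,y}|f(xy)-f(x)|^2\mu(y).$$

\begin{defin}
For a finite non-empty set $A$, let $\Lambda(A)$ be the minimum of $\En(f)$ over
unit vectors $f$ supported in $A$. The spectral profile of $\mu$ is
$\Lambda(v)=\inf\{\Lambda(A):|A|\le v\}$, $v\ge1$. For $s>0$, set
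$$g(s)=(L+s)^{-1}(e,e)=\sum_{k\ge0}\frac{\mu^{(k)}(e)}{(1+s)^{k+1}},
\qquad \theta(s)=sg(s).$$
\end{defin}

We have $\theta\le 1$. As $G$ is infinite, $L$ has no kernel in $\ell^2(G)$, so
$\theta(s)\to0$ as $s\to0$. The walk is transient exactly when $g$ is bounded. By
Jensen's inequality, the compression of $s(L+s)^{-1}$ to $\ell^2(A)$ has norm at
least $s/(\Lambda(A)+s)$. Its trace is $\theta(s)|A|$. Hence
\begin{equation}\label{trace}
\theta(s)|A|\ge \frac{s}{\Lambda(A)+s}.
\end{equation}
In particular, $\Lambda(v)>0$ for all $v$. By Kesten's theorem, $G$ is amenable if
and only if $\Lambda(v)\to0$ as $v\to\infty$.

\begin{defin}
Fix $\kappa>0$ and set
$$Z_n=\E\big(e^{-\kappa|R_n|}\big),\qquad
Z^e_n=\E\big(e^{-\kappa|R_n|};X_n=e\big),\qquad
J(n)=\min_{v\in\{1,2,\dots\}}\{\kappa v+n\Lambda(v)\}.$$
\end{defin}

Thus $J(n)$ is the cost of the best confinement strategy. It is $o(n)$ when $G$ is
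amenable. To avoid questions of parity, \emph{$n$ is even in all statements about
$Z_n$, $Z_n^e$ and their variants}. We write $a\simeq b$ when $a/b$ is bounded
above and below by positive constants, and $a\sim b$ when $a/b\to1$.

\subsection{The range of an arbitrary symmetric walk}

The first result is an inequality with absolute constants.

\begin{theo}\label{th-range}
Let $n,v\ge1$, $\epsilon\in(0,1/2]$ and $s=\Lambda((1+\epsilon)v)$. Then
$$(1-\Lambda(v))^n\le \Pp(|R_n|\le v)\le
\exp\Big(-s\big[(1-\epsilon)n-30\epsilon^{-2}v\,g(s)\big]\Big).$$
\end{theo}

For a transient walk on an amenable group and $1\ll v\ll n$, this places
$-\log\Pp(|R_n|\le v)$ between $(1-o(1))n\Lambda((1+o(1))v)$ and
$(1+o(1))n\Lambda(v)$. The condition $v\ll n$ cannot be dropped, since the typical
range is of order $n$. Our main theorem is the following.

\begin{theo}\label{th-main}
Assume that $s=J(n)/n\le1/2$. Then
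$$|\log Z_n+J(n)|\le (2+410/\kappa)\,J(n)\sqrt{\theta(s)},$$
and the same bound holds for $Z_n^e$. In particular, if $G$ is amenable,
$$-\log Z_n\sim-\log Z_n^e\sim J(n).$$
If, in addition, the walk is transient, the relative error is $O(\sqrt{J(n)/n})$.
\end{theo}

\begin{exa}
Let $G$ have polynomial volume growth of degree $D$, and let
$\mu(x)\simeq(1+|x|)^{-2-D}$, where $|\cdot|$ is a word-length. This is the
critical measure of \cite{SCZ}, for which $\mu^{(n)}(e)\simeq(n\log n)^{-D/2}$.
Here $\Lambda(v)\simeq v^{-2/D}\log v$ for large $v$ (see \cite{SCZ-iso}), so that
$J(n)\simeq(n\log n)^{D/(D+2)}$. The weights are prescribed only up to constants,
and the walk need not have a scaling limit. Nevertheless $-\log Z_n\sim J(n)$.
\end{exa}

\subsection{Groups of polynomial volume growth}

The next theorem identifies the order and the sign of the second term. It shows
that the error in Theorem \ref{th-main} is optimal.

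\begin{theo}\label{th-second}
Assume that $G$ has polynomial volume growth of degree $D\ge3$ and that $\mu$ has
finite support. Then, for large $n$,
$$\log Z_n+J(n)\simeq\log Z^e_n+J(n)\simeq n^{(D-1)/(D+2)}.$$
\end{theo}

\begin{cor}\label{cor-Zd}
Let $\omega_d$ and $\lambda_d$ be the volume and the lowest Dirichlet eigenvalue
of the unit ball of $\mathbb R^d$, and set
$c_{d,\kappa}=\min_{r>0}\{\kappa\omega_dr^d+\lambda_d/(2dr^2)\}$. For simple random
walk on $\mathbb Z^d$, $d\ge3$,
$$\log Z_n=-c_{d,\kappa}\,n^{d/(d+2)}+O\big(n^{(d-1)/(d+2)}\big).$$
For $d=2$, the same holds with remainder $O(n^{1/4}\sqrt{\log n})$.
\end{cor}

A second term of order $n^{(d-1)/(d+2)}$, the surface area of the optimal ball,
was predicted by Lubensky \cite{Lu}. See \cite{Bo,BC} for earlier quantitative
work. The best previous bound known to us is due to Ding, Fukushima, Sun and Xu
\cite{DFSX}. It is of surface order up to a power of $\log n$.

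\begin{rem}
We do not prove that the second term has a limiting coefficient, as \cite{Lu}
also predicts. Nor do we remove the factor $\sqrt{\log n}$ when $d=2$.
\end{rem}

When the walk satisfies a local limit theorem, the leading constant can be read
off from the limit process (Theorem \ref{th-limit}). This gives the
Donsker--Varadhan theorem in its classical form on torsion-free nilpotent groups,
both for finitely supported measures and for the stable-like measures of
\cite{CKSWZ2}.

\subsection{Local times and wreath products}

Let $F:[0,\infty)\to[0,\infty)$ be concave and not identically zero, with $F(0)=0$
and $F(l)=o(l)$ at infinity. A jump at $0$ is allowed. Set
$$S_F(f)=n\En(f)+\sum_xF(nf(x)^2),\qquad J_F(n)=\inf_f S_F(f),$$
where $f$ runs over finitely supported unit vectors. If
$F=\kappa\one_{(0,\infty)}$ then $J_F=J$.

\begin{theo}\label{th-F}
If $G$ is amenable then, for every such $F$,
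$$-\log\E\Big(e^{-\sum_xF(l_n(x))}\Big)\sim
-\log\E\Big(e^{-\sum_xF(l_n(x))};X_n=e\Big)\sim J_F(n).$$
\end{theo}

On $\mathbb Z^d$, results of this type were proved in \cite{BK,SCZ-dv} under
scaling assumptions on both $F$ and $\mu$. Theorem \ref{th-F} determines the
logarithm of the return probability of a switch-walk-switch walk on $K\wr G$, to
first order, for all amenable $K$ and $G$ (Theorem \ref{th-wreath}).

\subsection{A short guide}

Section \ref{sec-mart} contains the method. We treat the sites not yet visited as
soft obstacles and recompute a positive supersolution each time the walk discovers
a site. The accumulated cost of these updates is a determinant, which we bound for
every path. We never enumerate the possible ranges, and this is why long jumps
cause no difficulty. Determinants appear in a related role in the local time
densities of \cite{BHK} and in the martingales of \cite{ST}. Rank-one updates of a
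resolvent are also the basis of the barrier method of \cite{BSS}.

Section \ref{sec-range} proves Theorems \ref{th-range} and \ref{th-main}.
Section \ref{sec-poly} treats groups of polynomial growth. Section \ref{sec-F}
proves Theorem \ref{th-F}, and Section \ref{sec-wp} applies it to wreath products.

\section{Adapted potentials and a supermartingale}\label{sec-mart}

\subsection{The supermartingale}

A \emph{potential of height $a>0$} is a function $V:G\to[0,a]$ equal to $a$
outside a finite set. Let $\lambda(V)$ be the bottom of the spectrum of $L+V$.
Fix $z\ge0$. When $z<a$ and $z<\lambda(V)$, set
$$\Gamma_V=(L+V-z)^{-1},\qquad u_V(x)=\sum_y\Gamma_V(x,y).$$

\begin{lem}\label{lem-u}
The function $u_V$ is bounded, $u_V\ge1/(a-z)$, and $Pu_V\le e^{V-z}u_V$. Let $V'$
be another such potential, of any height, with $V'\ge V$ outside a point $x$. Then,
with $c=(V(x)-V'(x))_+$,
$$u_{V'}(x)\le\big(1+c\,\Gamma_{V'}(x,x)\big)\,u_V(x).$$
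\end{lem}

\begin{proof}
The kernel $\Gamma_V=\int_0^\infty e^{-t(1+a-z)}e^{t(P+a-V)}dt$ is non-negative.
We use the resolvent identity
\begin{equation}\label{res}
\Gamma_{V'}=\Gamma_V+\Gamma_{V'}(V-V')\Gamma_V .
\end{equation}
For the constant potential $a$, we have $u_a=1/(a-z)$. Applying (\ref{res}) to the
pair $a,V$ gives
$$u_V=\frac{1+\Gamma_V(a-V)}{a-z},$$
where $a-V\ge0$ has finite support. So $u_V$ is bounded, $u_V\ge1/(a-z)$, and
$(L+V-z)u_V=1$. Consequently $Pu_V\le(1+V-z)u_V\le e^{V-z}u_V$.

For the last assertion, discard the non-positive terms in (\ref{res}). This gives
$\Gamma_{V'}(x,y)\le(1+c\Gamma_{V'}(x,x))\Gamma_V(x,y)$. Now sum over $y$.
\end{proof}

\begin{pro}\label{pro-mart}
Let $0\le z<a_-\le a_+$ and $V_{-1}\equiv a_-$. For $k\ge0$, let $V_k$ be a
potential with height in $[a_-,a_+]$, determined by $X_0,\dots,X_k$, such that
$V_k\ge V_{k-1}$ outside $X_k$. Let $\Omega_n$ be the event that $\lambda(V_k)>z$
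for all $k<n$. On $\Omega_n$, set
$$\Delta_n=\prod_{0\le k<n}\big(1+c_k\Gamma_{V_k}(X_k,X_k)\big),\qquad
c_k=\big(V_{k-1}(X_k)-V_k(X_k)\big)_+ .$$
Then
$$\E\Big(\Delta_n^{-1}e^{-\sum_{0\le k<n}V_k(X_k)};\Omega_n\Big)
\le\frac{a_+-z}{a_--z}\,e^{-nz}.$$
\end{pro}

\begin{proof}
Set
$$M_n=\one_{\Omega_n}\Delta_n^{-1}e^{nz-\sum_{0\le k<n}V_k(X_k)}\,u_{V_{n-1}}(X_n).$$
The event $\Omega_{n+1}\subset\Omega_n$ is determined by $X_0,\dots,X_n$. On this
event, Lemma \ref{lem-u} gives
\begin{align*}
\E\big(u_{V_n}(X_{n+1})\mid X_0,\dots,X_n\big)&\le e^{V_n(X_n)-z}u_{V_n}(X_n)\\
&\le e^{V_n(X_n)-z}\big(1+c_n\Gamma_{V_n}(X_n,X_n)\big)u_{V_{n-1}}(X_n).
\end{align*}
Hence $\E M_{n+1}\le\E M_n$. To conclude, note that $M_0=1/(a_--z)$ and
$u_{V_{n-1}}\ge1/(a_+-z)$.
\end{proof}

\subsection{The cost of the updates}

\begin{lem}\label{lem-det}
Let $s,\gamma>0$, $0\le z\le s$ and $a\ge4s$. Let $W_0,\dots,W_m$ be potentials of
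height $a$, where $W_i$ is obtained from $W_{i-1}$ by lowering its value at one
point $x_i$ by $c_i\ge0$. Assume that $\lambda(W_m)\ge z+\gamma$ and that $W_m=a$
outside a set $A$ with $|A|\le v$. Then
$$\sum_{i=1}^m\log\big(1+c_i\Gamma_{W_i}(x_i,x_i)\big)\le
\theta(s)\Big(\frac{3ma}{s}+6v\log\big(1+\frac a\gamma\big)\Big).$$
\end{lem}

\begin{proof}
Put $H_i=L+W_i-z$ and $U=W_0-W_m$. The operator $H_{i-1}H_i^{-1}$ is a rank-one
perturbation of $I$, with determinant $1+c_i\Gamma_{W_i}(x_i,x_i)$. The product of
these operators is $H_0H_m^{-1}=I+U\Gamma_{W_m}$. So the sum to be estimated equals
$$\log\det\big(I+U^{1/2}\Gamma_{W_m}U^{1/2}\big).$$

Let $\Pi$ be the spectral projection of $L+W_m$ on $[0,2s]$. If $t\ge z+\gamma$
then
$$\frac1{t-z}\le\frac{3}{t+s}+\frac{\one_{\{t\le2s\}}}{\gamma},\qquad
\one_{\{t\le2s\}}\le\frac{3s}{t+s}.$$
Since $(L+W_m+s)^{-1}\le(L+s)^{-1}$ as quadratic forms, we obtain
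$$\Gamma_{W_m}\le3(L+s)^{-1}+\gamma^{-1}\Pi,\qquad \Pi\le3s(L+s)^{-1}.$$
A unit vector $\phi$ in the range of $\Pi$ satisfies $a\|\phi\one_{A^c}\|^2\le2s$,
hence $\|\phi\one_A\|^2\ge1/2$. Summing over an orthonormal basis of that range,
$$\operatorname{rank}\Pi\le2\sum_{x\in A}\Pi(x,x)\le6v\theta(s).$$

The function $U$ takes values in $[0,a]$ and is supported on at most $m$ points.
Thus $U^{1/2}\Gamma_{W_m}U^{1/2}\le S+T$, where $S,T$ are non-negative definite
matrices with
$$\tr S\le3ma\,g(s),\qquad\|T\|\le a/\gamma,\qquad
\operatorname{rank}T\le6v\theta(s).$$
The lemma follows from $\log\det(I+S+T)\le\tr S+\log\det(I+T)$.
\end{proof}

\subsection{Soft and hard obstacles}

The next lemma uses the truncation familiar from the theory of Faber--Krahn
inequalities \cite{Gr}.

\begin{lem}\label{lem-soft}
If $|A|\le v$, $v\ge 1$ and $a,m>0$, then
$$\frac1{\lambda(a\one_{A^c})}\le\frac1{\Lambda(v+m)}+\frac{v+m}{am}.$$
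\end{lem}

\begin{proof}
Let $f\ge0$ be a finitely supported unit vector. Set $p=a\|f\one_{A^c}\|^2$,
$t=\sqrt{p/(am)}$ and $h=(f-t)_+$. At most $m$ points outside $A$ have $f>t$, so
$|\supp h|\le v+m$. Moreover, $\En(h)\le\En(f)$ and
$$\|f-h\|^2\le vt^2+\frac pa=p\,\frac{v+m}{am}.$$
By the Cauchy--Schwarz inequality,
$$1\le\|h\|+\|f-h\|\le\sqrt{\frac{\En(f)}{\Lambda(v+m)}}+\sqrt{p\,\frac{v+m}{am}}
\le\sqrt{\En(f)+p}\,\sqrt{\frac1{\Lambda(v+m)}+\frac{v+m}{am}}.$$
The infimum of $\En(f)+p$ over $f$ is $\lambda(a\one_{A^c})$.
\end{proof}

\section{The range}\label{sec-range}

We write $P_A=\one_AP\one_A$. The largest eigenvalue of $P_A$ is $1-\Lambda(A)$.
We shall also use the bound $\log(1+x)\le3x^{1/3}$, $x\ge0$.

\subsection{Small range}

\begin{proof}[Proof of Theorem \ref{th-range}]
Let $|A|\le v$. Started at a maximum point of a non-negative top eigenfunction of
$P_A$, the walk stays in $A$ for $n$ steps with probability at least
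$(1-\Lambda(A))^n$. Translation invariance gives the lower bound.

For the upper bound, set
$$a=3s/\epsilon^2,\qquad z=(1-\epsilon)s,\qquad\gamma=\epsilon s/2.$$
By Lemma \ref{lem-soft} with $m=\epsilon v$, every set $A$ with $|A|\le v$
satisfies $\lambda(a\one_{A^c})\ge s/(1+\epsilon/2)\ge z+\gamma$. Take
$V_k=a\one_{G\setminus R_{k+1}}$, so that $V_k(X_k)=0$. The event
$\{|R_n|\le v\}$ is contained in $\Omega_n$. On this event, Lemma \ref{lem-det}
gives
$$\log\Delta_n\le v\theta(s)\big(9\epsilon^{-2}+6\log(1+6\epsilon^{-3})\big)
\le30\epsilon^{-2}v\theta(s).$$
Apply Proposition \ref{pro-mart} with $a_-=a_+=a$.
\end{proof}

\begin{rem}
The group structure plays no role in this upper bound. It holds for every
symmetric Markov kernel on a countable set and every starting point, with
$g(s)=\sup_x(L+s)^{-1}(x,x)$.
\end{rem}

\subsection{Obstacles of increasing height}

A fixed height does not give the optimal error in Theorem \ref{th-main}. We raise
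the height as the range approaches its final size. By Lemma \ref{lem-u}, raising
the potential costs nothing.

\begin{proof}[Proof of Theorem \ref{th-main}]
Write $J=J(n)$, $\theta=\theta(s)$ and $\delta=\sqrt\theta\le1$. Let $v$ achieve
the minimum in $J$. Then $1\le v\le J/\kappa$ and $\Lambda(v)<s$. Applying
(\ref{trace}) to nearly optimal sets, and to $\{e\}$, we get
\begin{equation}\label{basic}
\theta J/\kappa\ge1/2,\qquad \sqrt{J/\kappa}\le\sqrt2\,\delta J/\kappa,\qquad
s\le2\delta .
\end{equation}

\emph{Lower bound on $Z^e_n$.} As $n$ is even, translation invariance gives
$$|A|Z^e_n\ge e^{-\kappa|A|}\tr P_A^n\ge e^{-\kappa|A|}(1-\Lambda(A))^n$$
for every finite $A$. Since $-\log(1-t)\le t+t^2$ on $[0,1/2]$, it follows that
$$-\log Z_n\le-\log Z_n^e\le J+Js+\log(J/\kappa)\le J+(2+2/\kappa)\delta J.$$

\emph{A bound for soft obstacles.} We claim that, for $\beta>0$ and every finite
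non-empty $A$,
\begin{equation}\label{softJ}
n\lambda\big(s\beta^{-2}\one_{A^c}\big)\ge J-\kappa|A|-2\beta J.
\end{equation}
Set $m=\beta J/\kappa$ and $\sigma=(J-\kappa|A|-\beta J)/n\le s$. We may assume
that $\sigma>0$. Then $(|A|+m)/m\le1/\beta$, and the definition of $J$ gives
$\Lambda(|A|+m)\ge\sigma$. By Lemma \ref{lem-soft},
$\lambda(s\beta^{-2}\one_{A^c})\ge\sigma/(1+\beta\sigma/s)\ge\sigma-\beta s$. This
proves (\ref{softJ}).

\emph{Upper bound on $Z_n$.} Fix $y\in[\kappa,J]$ and define $z$ by
$nz=J-y-\delta J$. We show that
\begin{equation}\label{tail}
\Pp(\kappa|R_n|\le y)\le\frac6\theta\exp\big(-nz+404\,\delta J/\kappa\big).
\end{equation}
This is trivial if $z<0$, so assume $z\ge0$. Put $b_j=2^j\delta$ and
$a_j=16s/b_j^2$. If $\kappa|A|\le y$, let $j(A)\ge0$ be the integer $j$ such that
$$b_jJ\le y-\kappa|A|+\delta J<2b_jJ.$$
Otherwise, put $j(A)=0$. Every $j$ that occurs has $b_j\le2$, so $a_j\ge4s$. The
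index $j(A)$ does not increase as $A$ grows. Therefore the potentials
$$V_k=a_{j(R_{k+1})}\one_{G\setminus R_{k+1}}$$
satisfy the hypotheses of Proposition \ref{pro-mart} with $a_-=4s$ and
$a_+=16s/\theta$. Note that $V_k(X_k)=0$ and $(a_+-z)/(a_--z)\le6/\theta$.

Consider a path with $\kappa|R_n|\le y$. If $k<n$ and $j(R_{k+1})=j$, then
(\ref{softJ}) with $\beta=b_j/4$ gives
$$\lambda(V_k)\ge z+b_js/2.$$
So $\Omega_n$ holds. Only the times at which a new site is discovered contribute to
$\Delta_n$. Group these times according to the value of $j$. By (\ref{basic}), the
group with index $j$ has at most $b_jJ/\kappa+1\le3b_jJ/\kappa$ elements, and
$c_k\le a_j$ for each of them. We replace each $c_k$ by $a_j$ and apply Lemma
\ref{lem-det} with $a=a_j$, $\gamma=b_js/2$ and $v=J/\kappa$. The contribution of
the group to $\log\Delta_n$ is at most
$$\frac{\theta J}{\kappa}\Big(\frac{144}{b_j}+6\log\big(1+\frac{32}{b_j^3}\big)\Big)
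\le\frac{202\,\theta J}{\kappa b_j}.$$
Since $\sum_j1/b_j\le2/\delta$, we get $\log\Delta_n\le404\,\delta J/\kappa$.
Proposition \ref{pro-mart} now yields (\ref{tail}).

Finally, use (\ref{tail}) with $y=\kappa k$, and the bound $6/\theta\le12J/\kappa$:
$$Z_n\le e^{-J}+\sum_{1\le k\le J/\kappa}e^{-\kappa k}\Pp(|R_n|\le k)
\le13(J/\kappa)^2\exp\big(-J+\delta J+404\,\delta J/\kappa\big).$$
For $x\ge1$ we have $\log(13x^2)\le4.1\sqrt x$. By (\ref{basic}), the prefactor is
thus at most $e^{6\delta J/\kappa}$. This proves the stated inequality. If $G$ is
amenable then $s\to0$, so $\theta(s)\to0$. If the walk is transient then
$\theta(s)=O(s)$.
\end{proof}

\section{Groups of polynomial volume growth}\label{sec-poly}

\subsection{The second term}

In this subsection, $G$ has polynomial volume growth of degree $D$ and $\mu$ has
finite support. Constants may depend on $\mu$ and $\kappa$. Let $\partial A$ be the
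outer vertex boundary of $A$ in the Cayley graph defined by $\supp\mu$. We use the
classical estimates (see \cite{CS,HSC})
$$\Lambda(v)\simeq v^{-2/D},\qquad|\partial A|\ge c|A|^{1-1/D},\qquad
\mu^{(2n)}(e)\simeq n^{-D/2}.$$
They give $J=J(n)\simeq n^{D/(D+2)}$ and, with $s=J/n$,
$$J\sqrt s\simeq n^{(D-1)/(D+2)}.$$
The infimum of $\kappa|A|+n\Lambda(A)$ may be taken over connected sets containing
$e$, so it is attained. Let $A$ be a minimizer and $\phi\ge0$ a unit top
eigenfunction of $P_A$. Set $b=\one_{A^c}P\phi$, so that
$(L-\Lambda(A))\phi=-b$ on $G$.

\begin{lem}\label{lem-bdry}
For large $n$, we have $b^2\ge c/n$ on $\partial A$, and
$|\partial A|\simeq J\sqrt s$.
\end{lem}

\begin{proof}
Since $c|A|^{-2/D}\le\Lambda(A)\le s$ and $\kappa|A|\le J$, we have $|A|\simeq J$.
Hence $|\partial A|\ge cJ\sqrt s$.

For $x\in A$, the function $\phi'=\phi-\phi(x)\one_{\{x\}}$ satisfies
$$\langle\phi',(L-\Lambda(A))\phi'\rangle=\phi(x)^2\big(L(x,x)-\Lambda(A)\big)
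\le\phi(x)^2.$$
Comparing $A$ with $A\setminus\{x\}$, minimality gives
$\kappa(1-\phi(x)^2)\le n\phi(x)^2$. So $\phi^2\ge\kappa/(n+\kappa)$ on $A$, and
therefore $b^2\ge c/n$ on $\partial A$. Summing the equation for $\phi$ over $G$,
we find $\sum b=\Lambda(A)\sum\phi\le s\sqrt{|A|}$. Thus
$|\partial A|\le Cs\sqrt{nJ}=CJ\sqrt s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-second}]
As $D\ge3$, the walk is transient. Theorem \ref{th-main} gives
$\log Z_n+J\le CJ\sqrt s$. It remains to show that $\log Z_n^e+J\ge cJ\sqrt s$.

Let $\omega$ be a random subset of $G$ that contains each site independently with
probability $p=e^{-\kappa}$. For every $x$, $Z^e_n$ is the mean of
$P_\omega^n(x,x)$. Sum over $x\in A\cup\partial A$ and restrict to the event
$A\subset\omega$. With $B=\omega\cap\partial A$, we get
\begin{equation}\label{entropy}
|A\cup\partial A|\,Z_n^e\ge e^{-\kappa|A|}\,\E\big((1-\Lambda(A\cup B))^n\big).
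\end{equation}
The function $\psi=\phi+\frac12b\one_B$ has $\|\psi\|^2\le2$. Since $L\le2$,
$$\langle\psi,(L-\Lambda(A))\psi\rangle\le-\|b\one_B\|^2+\tfrac12\|b\one_B\|^2.$$
By Lemma \ref{lem-bdry}, it follows that $n\Lambda(A\cup B)\le n\Lambda(A)-c|B|$.
With probability at least $p/2$, we have $|B|\ge p|\partial A|/2$. So
(\ref{entropy}) yields
$$-\log Z_n^e\le J-c'|\partial A|+Js+C\log n.$$
The last two terms are $o(J\sqrt s)$, and $|\partial A|\simeq J\sqrt s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Zd}]
When $d\ge3$, $\theta(s)=O(s)$. When $d=2$, $\theta(s)=O(s\log(1/s))$. By Theorem
\ref{th-main}, it suffices to show that $|J-J_c|\le CJ\sqrt s$, where
$J_c=c_{d,\kappa}n^{d/(d+2)}$. By the Faber--Krahn inequality, $J_c$ is the minimum
of
$$\kappa|\{\Phi\ne0\}|+\frac{n}{2d}\,\frac{\|\nabla\Phi\|_2^2}{\|\Phi\|_2^2}$$
over $\Phi\in H^1(\mathbb R^d)$. It is attained by the ground state of a ball of
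radius $r\simeq s^{-1/2}$.

First, let $\Phi$ be the multilinear interpolation of $\phi$ on the unit cubes of
the lattice. Jensen's inequality gives $\|\nabla\Phi\|_2^2\le2d\,\En(\phi)$.
Comparison with the step function defined by $\phi$ gives
$\|\Phi\|_2\ge1-C\sqrt s$. Also, $|\{\Phi\neq0\}|\le|A|+C|\partial A|$. By Lemma
\ref{lem-bdry}, $J_c\le J+CJ\sqrt s$.

Next, let $\Phi$ be the normalized ground state of the optimal ball, and let $f(x)$
be its mean over $x+[0,1]^d$. Then $2d\,\En(f)\le\|\nabla\Phi\|_2^2$ by Jensen's
inequality, and $\|f\|\ge1-C/r$ by the Poincar\'e inequality on cubes. Also,
$|\supp f|\le\omega_dr^d+Cr^{d-1}$. Hence $J\le J_c+CJ\sqrt s$.
\end{proof}

\subsection{Walks with a local limit}

Let $N$ be a simply connected nilpotent Lie group with a Haar measure. Let $(h_t)$
be a convolution semigroup of continuous symmetric probability densities on $N$,
with operators $P_t$. Let $\Lambda_N(v)$ be the infimum of its Dirichlet form over
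unit vectors of $L^2(N)$ that vanish outside a set of measure $v$. This is finite,
because $C_c^\infty(N)$ lies in the domain of the form.

\begin{defin}\label{def-L}
We say that $\mu$ has \emph{local limit $(N,h)$ with exponent $\rho>0$} if there
are Borel maps $\iota_n:N\to G$ whose fibers, called cells, all have measure
$n^{-\rho}$, and such that for each compact set $\Omega\subset N$:
\begin{enumerate}
\item the largest diameter of a cell meeting $\Omega$ tends to $0$;
\item whenever $k_n/n\to t>0$, we have
$n^\rho\mu^{(k_n)}(\iota_n(x)^{-1}\iota_n(y))\to h_t(x^{-1}y)$ uniformly on
$\Omega\times\Omega$.
\end{enumerate}
\end{defin}

On a torsion-free finitely generated nilpotent group, the local limit theorems of
\cite{Al} and \cite{CKSWZ2} take this form. The first applies to finitely supported
$\mu$ with $\mu(e)>0$, and gives $\rho=D/2$. The second applies to a class of
stable-like measures, among them measures carried by the powers of the generators.
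In both cases the cells are dilated translates of a bounded fundamental domain, and
$N$ carries the limit of the dilated group laws.

\begin{theo}\label{th-limit}
If $\mu$ has local limit $(N,h)$ with exponent $\rho$, then
$v^{1/\rho}\Lambda(v)\to\Lambda_N(1)>0$ and
$$-\log Z_n\sim(1+\rho)\,\kappa^{\frac1{1+\rho}}
\big(\Lambda_N(1)/\rho\big)^{\frac\rho{1+\rho}}\;n^{\frac\rho{1+\rho}}.$$
\end{theo}

\begin{proof}
Fix $t,v>0$ and odd integers $k=k_n\sim tn$. Let $M_n$ be the supremum of
$\langle f,P^kf\rangle$ over unit vectors with $|\supp f|\le vn^\rho$. Let
$M=M(t,v)$ be the supremum of $\langle f,P_tf\rangle$ over unit vectors of $L^2(N)$
that vanish outside a set of measure $v$.

\emph{Step 1: $M_n\to M$.} Identify $\ell^2(G)$ isometrically with the functions
on $N$ that are constant on cells. On the cells meeting a fixed compact set, the
difference between $P^k$ and $P_t$ tends to $0$ in operator norm. In the definition
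of $M$ we may use continuous functions whose support is compact and has measure
less than $v$. Discretizing them gives $\liminf M_n\ge M$.

For the converse we localize. Since $N$ is amenable, there is a non-negative unit
vector $w\in C_c(N)$ with $\langle w,P_tw\rangle>1-\epsilon$. For large $n$, its
normalized discretization $w_n$ satisfies $\langle w_n,P^kw_n\rangle\ge1-2\epsilon$.
Given a unit vector $f\ge0$ on $G$, put
$$f_\xi(x)=f(\xi x)w_n(x),\qquad r_f(y)=\sum_xf(x)f(xy)\in[0,1].$$
Then $\sum_{\xi\in G}\|f_\xi\|^2=1$ and
$$\sum_{\xi\in G}\langle f_\xi,P^kf_\xi\rangle=\sum_y\mu^{(k)}(y)r_f(y)r_{w_n}(y)
\ge\langle f,P^kf\rangle-2\epsilon.$$
Each $f_\xi$ lives on the cells meeting $\supp w$, and
$|\supp f_\xi|\le|\supp f|$. Therefore $\limsup M_n\le M+2\epsilon$.

\emph{Step 2: from $M_n$ to $\Lambda$.} With $d=1-M_n$ and any $\epsilon>0$, we
claim that
\begin{equation}\label{MLambda}
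\big[(1-\sqrt d)^2-(1+1/\epsilon)d\big]\,\Lambda((1+\epsilon)vn^\rho)
\le d/k\le\Lambda(vn^\rho).
\end{equation}
The second inequality follows from $I-P^k\le kL$. For the first, let $f$ be a unit
vector supported in a set $A$, with $\langle f,P^kf\rangle=1-d'$. Put $a=1/k$ and
$\phi=a(L+a)^{-1}f$. As $k$ is odd, $L(L+a)^{-1}\le I-P^k$, so
$$\En(\phi)+a\|\phi-f\|^2=a\langle f,L(L+a)^{-1}f\rangle\le ad'.$$
Hence $(1-\sqrt{d'})^2\lambda(a\one_{A^c})\le ad'$. Apply Lemma \ref{lem-soft} with
$m=\epsilon vn^\rho$ and let $d'\to d$. This proves (\ref{MLambda}).

The same argument, and the proof of Lemma \ref{lem-soft}, work on $N$. They give
(\ref{MLambda}) with $d=1-M$, with $t$ in place of $k$, and with
$\Lambda_N(\cdot)$ in place of $\Lambda(\cdot\,n^\rho)$.

\emph{Step 3.} Combine the two versions of (\ref{MLambda}), letting first
$n\to\infty$ and then $t\to0$. We obtain
$$\Lambda_N((1+\epsilon)v)\le\liminf n\Lambda(vn^\rho),\qquad
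\limsup n\Lambda((1+\epsilon)vn^\rho)\le\Lambda_N(v).$$
So $n\Lambda(vn^\rho)\to\Lambda_N(v)$ at every continuity point of $\Lambda_N$. By
monotonicity, $v^{1/\rho}\Lambda(v)$ has a finite limit $c$, and
$\Lambda_N(v)=cv^{-1/\rho}$ for all $v$. We have $c>0$, because
$M(t,v)\le vh_t(e)<1$ for small $v$. Finally, minimize $\kappa v+cnv^{-1/\rho}$
over $v$ and apply Theorem \ref{th-main}.
\end{proof}

\begin{exa}
Replacing $\mu$ by $(\delta_e+\mu)/2$ divides $\Lambda$ by $2$, so periodicity is
no obstacle. For simple random walk on the discrete Heisenberg group,
$-n^{-2/3}\log Z_n$ therefore converges. The limit is determined by $\kappa$ and
the Faber--Krahn constant of the limiting sub-Laplacian.
\end{exa}

\section{Concave functionals of the local times}\label{sec-F}

In this section we prove Theorem \ref{th-F}. The function $F$ is non-decreasing,
positive and continuous on $(0,\infty)$, and $F(l)/l$ is non-increasing. Write
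$J=J_F(n)$ and $s=J/n$. Amenability and $F(l)=o(l)$ imply that $s\to0$.

Let $f\ge0$ be a finitely supported unit vector, let $T>0$, and put
$h=(f-\sqrt{T/n})_+$. Then $\supp h=\{nf^2>T\}$. Since
$\min\{l,T\}\le F(l)T/F(T)$, we have
\begin{equation}\label{trunc}
\En(h)\le\En(f),\qquad|\supp h|\le\frac{S_F(f)}{F(T)},\qquad
\|f-h\|^2\le\frac{T\,S_F(f)}{nF(T)}.
\end{equation}
It follows that $J\to\infty$. Otherwise, (\ref{trunc}) with $T=1$ would produce
functions with supports of bounded size, norms tending to $1$ and energies tending
to $0$. This would contradict $\Lambda(v)>0$.

\subsection{The lower bound on the expectation}

Fix $T$ and set $\tau=F(T)/T$. Take $f\ge0$ with $S_F(f)\le J+1$, let $h$ be as
above, and let $A=\supp h$. By (\ref{trunc}), $\|h\|\to1$ and $\log|A|=o(J)$. For
$x\in A$, let $l\mapsto\psi_x+\sigma_xl$ be a supporting line of $F$ at $nf(x)^2$.
Then $\psi_x\ge0$ and $0\le\sigma_x\le\tau$.

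Let $Q=e^{-\sigma/2}P_Ae^{-\sigma/2}$, with top eigenvalue $r$. By translation
invariance, and because $n$ is even,
$$|A|\,\E\Big(e^{-\sum_xF(l_n(x))};X_n=e\Big)\ge e^{-\sum_A\psi_x}\tr Q^n
\ge e^{-\sum_A\psi_x}\,r^n.$$
Testing $Q$ on $e^{\sigma/2}h$ gives
$$r\ge\frac{\|h\|^2-\En(h)}{\sum_Ae^{\sigma_x}h(x)^2}
\ge\frac{\|h\|^2-\En(f)}{\|h\|^2+e^\tau\sum_A\sigma_xf(x)^2}.$$
As $\En(f)\to0$, we get
$-\log r\le(e^\tau+o(1))\big(\En(f)+\sum_A\sigma_xf(x)^2\big)$. Since
$\psi_x+\sigma_xnf(x)^2=F(nf(x)^2)$, it follows that
$$-\log\E\Big(e^{-\sum_xF(l_n(x))};X_n=e\Big)\le(e^\tau+o(1))J.$$
Finally, $\tau\to0$ as $T\to\infty$.

\subsection{The upper bound on the expectation}

The potential suited to a site depends on its final local time, which is not known
in advance. We guess it at random and pay for the guess with a small fraction of
$F$. Fix $\epsilon\in(0,1/4)$, and set
$$a=s/\epsilon^2,\qquad F_a(l)=\min\{F(l),al\}.$$

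\begin{lem}\label{lem-cap}
For large $n$, we have $J_{F_a}(n)\ge(1-2\epsilon)J$.
\end{lem}

\begin{proof}
Since $a\to0$, there is a $T>0$ with $F(T)=aT$. Then $F_a=F$ on $[T,\infty)$. It
suffices to consider $f\ge0$ with $S_{F_a}(f)\le J$. By (\ref{trunc}) applied to
$F_a$, we have $\|f-h\|^2\le J/(na)=\epsilon^2$. On $\supp h$,
$F(nh^2)\le F(nf^2)=F_a(nf^2)$. Using $F(cl)\le cF(l)$ for $c\ge1$, we obtain
$$J\le S_F(h/\|h\|)\le(1-\epsilon)^{-2}S_{F_a}(f).\qedhere$$
\end{proof}

\begin{lem}\label{lem-lines}
There are an integer $l_0\ge1$, a finite or countable family of affine functions
$\psi_i+\sigma_il\ge F(l)$ on $[0,\infty)$ with $\psi_i,\sigma_i\ge0$, and a
probability vector $(w_i)$, with the following property. For every $l\ge l_0$
there is an index $i=i(l)$ such that
$$\psi_i+\sigma_il-\log w_i\le(1+2\epsilon)F(l).$$
\end{lem}

\begin{proof}
If $F$ is bounded, use the single constant function $\sup F$ and a large $l_0$.

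Otherwise, put $t_i=(1+\epsilon)^iF(l_0)$, $i\ge0$, where $l_0$ is so large that
$\sum_ie^{-\epsilon t_i}\le1$. Choose $w_i\ge e^{-\epsilon t_i}$. Let
$\psi_i+\sigma_il$ be a supporting line of $F$ at the point where $F=t_{i+1}$. If
$t_i\le F(l)<t_{i+1}$, then $\psi_i+\sigma_il\le t_{i+1}\le(1+\epsilon)F(l)$ and
$-\log w_i\le\epsilon F(l)$.
\end{proof}

Give the sites independent labels $\iota(x)$ with law $(w_i)$, independent of the
walk. Set
$$V_k(x)=\begin{cases}\min\{\sigma_{\iota(x)},a\}&\text{if }l_{k+1}(x)\ge l_0,\\
a&\text{otherwise,}\end{cases}$$
and
$$B=\{x:l_n(x)\ge l_0\},\qquad\Psi=\sum_{x\in B}\psi_{\iota(x)}.$$
For large $n$ we have $al_0\le\epsilon F(l_0)$, and so
$a\min\{l,l_0\}\le\epsilon F(l)$ for all $l$. Hence
$$\sum_{k<n}V_k(X_k)\le\epsilon\sum_xF(l_n(x))+\sum_{x\in B}\sigma_{\iota(x)}l_n(x).$$
Given the path, the event that $\iota(x)=i(l_n(x))$ for all $x\in B$ has
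probability $\prod_{x\in B}w_{i(l_n(x))}$. Also, $F(1)|B|\le\sum_xF(l_n(x))$.
Together with Lemma \ref{lem-lines}, these facts give
\begin{equation}\label{guess}
\E\Big(e^{-(1+4\epsilon)\sum_xF(l_n(x))}\Big)\le
\E\Big(e^{-\sum_{k<n}V_k(X_k)-\Psi-\epsilon F(1)|B|}\Big),
\end{equation}
where the second expectation is over both the walk and the labels.

Now freeze the labels. For all $l\ge0$ and all $i$, both $al$ and
$\psi_i+\min\{\sigma_i,a\}l$ are at least $F_a(l)$. So every finitely supported
unit vector $f$ satisfies $n\langle f,(L+V_k)f\rangle+\Psi\ge S_{F_a}(f)$ for
$k<n$. By Lemma \ref{lem-cap},
$$n\lambda(V_k)\ge(1-2\epsilon)J-\Psi,\qquad k<n.$$
Let $j\ge0$ be an integer such that $z=(1-(j+4)\epsilon)s$ is non-negative. On the
event $j\epsilon J\le\Psi<(j+1)\epsilon J$, we have $\lambda(V_k)\ge z+\epsilon s$
for all $k<n$. The potential is lowered only at the sites of $B$, once at each. By
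Lemma \ref{lem-det}, on this event,
$$\log\Delta_n\le\theta(s)|B|\big(3\epsilon^{-2}+6\log(1+\epsilon^{-3})\big)
\le\epsilon F(1)|B|$$
for large $n$, because $\theta(s)\to0$. By Proposition \ref{pro-mart} with
$a_\pm=a$, this event contributes at most
$$e^{-nz-j\epsilon J}=e^{-(1-4\epsilon)J}$$
to the right side of (\ref{guess}). There are at most $1/\epsilon$ such events.
Outside their union, $\Psi\ge(1-4\epsilon)J$. So the right side of (\ref{guess}) is
at most $(1+1/\epsilon)e^{-(1-4\epsilon)J}$. By Jensen's inequality,
$$-\log\E\Big(e^{-\sum_xF(l_n(x))}\Big)\ge
\frac{(1-4\epsilon)J-\log(1+1/\epsilon)}{1+4\epsilon}.$$
Since $J\to\infty$ and $\epsilon$ is arbitrary, Theorem \ref{th-F} follows. \qed

\section{Random walks on wreath products}\label{sec-wp}

Let $K$ be a countable group and $\eta$ a symmetric probability measure on $K$.
The wreath product $K\wr G$ is the semidirect product $(\bigoplus_GK)\rtimes G$.
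Identify $K$ with its copy at the site $e$. The switch-walk-switch measure on
$K\wr G$ is $q=\eta*\mu*\eta$.

Along a closed path of length $n$ in $G$, the lamp at $x$ is switched exactly
$2l_n(x)$ times. This gives the formula (see \cite{PSC})
\begin{equation}\label{wreath}
q^{(n)}(e)=\E\Big(\prod_{x\in G}\eta^{(2l_n(x))}(e_K);\,X_n=e\Big).
\end{equation}
Let $\mathfrak m$ be the spectral measure at $e_K$ of convolution by $\eta$.
Following \cite{SCZ}, extend $-\log\eta^{(2l)}(e_K)$ to real $l$ by
$$F_K(0)=0,\qquad F_K(l)=-\log\int_{[-1,1]}|t|^{2l}\,d\mathfrak m(t),\quad l>0.$$

\begin{theo}\label{th-wreath}
Assume that $G$ and $K$ are amenable and that $\eta$ is not a point mass. Then, as
$n\to\infty$ through even values,
$$-\log q^{(n)}(e)\sim\inf_{\|f\|=1}\Big\{n\En(f)+\sum_{x\in G}F_K(nf(x)^2)\Big\},$$
the infimum being over finitely supported $f$. If $K$ is finite and $\eta$ is
uniform then, with $\kappa=\log|K|$,
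$$-\log q^{(n)}(e)=J(n)\Big(1+O\big(\sqrt{\theta(J(n)/n)}\big)\Big).$$
\end{theo}

\begin{proof}
The function $F_K$ is non-negative, and it is concave by H\"older's inequality.
We have $F_K(1)>0$ because $\eta$ is not a point mass, and $F_K(l)=o(l)$ by
Kesten's theorem. The first assertion follows from (\ref{wreath}) and Theorem
\ref{th-F}. If $\eta$ is uniform on a finite group, (\ref{wreath}) reads
$q^{(n)}(e)=Z_n^e$, and Theorem \ref{th-main} applies.
\end{proof}

\begin{rem}
The lower bound on $q^{(n)}(e)$ in \cite[Section 6]{SCZ} assumes strong control,
polynomial volume growth, and regular variation of the scale function and of $F_K$.
It has an unspecified constant in the exponent. The exact asymptotics of
\cite{SCZ-dv} require $G=\mathbb Z^d$ and $\mu$ attracted to an operator-stable
law. Theorem \ref{th-wreath} needs none of these hypotheses.
\end{rem}

\begin{exa}
Let $G$ be a torsion-free nilpotent group and let $\mu$ have local limit $(N,h)$
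with exponent $\rho$. If $\eta$ is uniform on a finite non-trivial group $K$, then
Theorems \ref{th-limit} and \ref{th-wreath} give, for even $n$,
$$-\log q^{(n)}(e)\sim(1+\rho)\,(\log|K|)^{\frac1{1+\rho}}
\big(\Lambda_N(1)/\rho\big)^{\frac\rho{1+\rho}}\;n^{\frac\rho{1+\rho}}.$$
\end{exa}

\end{document}
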